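\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\eps}{\varepsilon}

\title{Cubic expanders of large girth are not snarks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \textit{snark} is a bridgeless cubic graph with no proper 3-edge-colouring.
Jaeger and Swart conjectured that snarks have bounded girth and bounded cyclic
connectivity. Kochol disproved the first conjecture, and the second is open even
with an arbitrarily large bound. We prove that the girth is bounded for
expanders: for every $\eps>0$ there is a $g$ such that every cubic graph of girth
at least $g$, whose nontrivial eigenvalues lie in $[-3+\eps,3-\eps]$, is
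3-edge-colourable. Without the girth assumption, the resistance and weak oddness
of a snark satisfying this eigenvalue bound are at most a constant times its
number of short cycles. The proof builds a sparse subgraph which corrects
parities through attachments that we call \textit{ports}.
\end{abstract}

\section{Introduction}

We call a bridgeless cubic graph a \textit{snark} if it has no proper
3-edge-colouring, with no requirement on girth or connectivity. Tutte's 5-flow
conjecture and the Berge--Fulkerson conjecture are easy for colourable cubic
graphs, so a central question is which structural conditions rule out snarks.

One approach is to measure how badly colourability fails. The
\textit{resistance} $r(G)$ is the least number of edges whose deletion leaves a
3-edge-colourable graph. The \textit{weak oddness} $\omega'(G)$ is the least
number of components of odd order in a spanning subgraph with all degrees even.
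These and other measures are surveyed by Fiol, Mazzuoccolo and Steffen
\cite{FMS}. Allie \cite{Allie} recently settled one of their conjectures by
proving that $\omega'(G)<2r(G)$ for every snark. Such results compare the
measures with each other. The problem of finding conditions which force them to
vanish goes back to two conjectures from 1980.

\begin{conjecture}[Jaeger and Swart \cite{JS}]\label{con_girth}
Every snark has girth at most $6$.
\end{conjecture}

\begin{conjecture}[Jaeger and Swart \cite{JS}]\label{con_cyclic}
No snark is cyclically $7$-edge-connected.
\end{conjecture}

Kochol \cite{Kochol} disproved Conjecture \ref{con_girth} by constructing snarks
of arbitrarily large girth. His graphs have cycle-separating cuts of size five.
Conjecture \ref{con_cyclic} is open even with $7$ replaced by any larger
constant, and the known colouring theorems say little about it. Bridgeless cubic
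graphs without a Petersen minor are colourable, the last case having been
completed in \cite{Apex}, but every cubic graph of girth at least six has such a
minor \cite{RST}. Almost all cubic graphs are Hamiltonian \cite{RW}, and hence
colourable, but this decides nothing for a given graph. Eigenvalue conditions are
known to force 1-factorisations \cite{FJ} and Hamilton cycles \cite{DMMPS} in
regular graphs, but those theorems require large degree.

For a cubic graph with adjacency eigenvalues
$3=\lambda_1\geq\dots\geq\lambda_n$, put
$\lambda(G)=\max(\lambda_2,-\lambda_n)$. We prove that \textit{$G$ is
3-edge-colourable whenever $\lambda(G)\leq3-\eps$ and its girth exceeds a
constant depending only on $\eps$} (Theorem \ref{thm_main}). Graphs of girth $g$
with this eigenvalue bound are cyclically $(\eps g/2)$-edge-connected, so this is
a case of Conjecture \ref{con_cyclic}; we do not prove the full conjecture. To
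our knowledge the result is new even for Ramanujan graphs. It also applies to
Cayley expanders, a case of the conjecture that no Cayley graph is a snark (see
\cite{ALZ}). Without the girth assumption, we bound $r(G)$ and $\omega'(G)$
linearly in the number of short cycles (Theorem \ref{thm_resistance}).

The proof follows the absorbing method \cite{RRS}, and the role of a robustly
matchable bipartite graph in it is as in Montgomery \cite{Montgomery}. Applying
the Local Lemma to all connected sets in order to retain expansion is an idea of
Frieze and Molloy \cite{FM}; see also \cite{BL}. Expansion along alternating
paths was used to construct matchings by Lyons and Nazarov \cite{LN}.

\section{Preliminaries}

Graphs are finite and simple. A cubic graph is 3-edge-colourable if it has a
perfect matching, and a colouring of its vertices black and white, such that
every edge outside the matching has ends of different colours. We write
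$\partial X$ for the set of edges leaving a vertex set $X$. If $\phi$ is the
minimum of $|\partial X|/|X|$ over nonempty sets containing at most half the
vertices of a cubic graph, then the Cheeger inequalities \cite{HLW} state that
\begin{equation}\label{eq_cheeger}
(3-\lambda_2)/2\leq\phi\leq\sqrt{6(3-\lambda_2)}.
\end{equation}
We use Hoeffding's inequality: the average of $m$ independent variables with
values in $[0,1]$ differs from its mean by more than $\delta$ with probability at
most $2\exp(-2\delta^2m)$. We also use two forms of the Lov\'asz Local Lemma.
They follow from the general form in \cite[Chapter 5]{AS} by taking weights
$2\Pr(A)$ and $\Pr(A)e^{|A|/4}$, respectively.

\begin{lemma}\label{lem_lll}
Consider finitely many events, each event $A$ being determined by a set of $|A|$
variables from an independent family. With positive probability none of them
occurs, provided that one of the following holds.
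\begin{enumerate}
\item[(i)] For each $A$, the events sharing a variable with $A$, including $A$,
have probabilities summing to at most $1/4$.
\item[(ii)] For each variable, the sum of $\Pr(A)e^{|A|/4}$ over the events
involving it is at most $1/8$.
\end{enumerate}
\end{lemma}

Until the end of the proof of Theorem \ref{thm_main}, fix $0<\eps\leq1$ and a
cubic graph $G$ on $n$ vertices with $\lambda(G)\leq3-\eps$. The integer
parameters $h,k,s$ are large in terms of $\eps$, and $o(1)$ refers to their
growth. \textit{The girth is large in terms of these parameters, so all the balls
of bounded radius considered below are trees.} Both sides of a bridge would
contain a cycle, so $G$ is bridgeless by \eqref{eq_cheeger}. By Petersen's
theorem it has a perfect matching $M$, which we fix. The \textit{partner} of $x$
in $M$ is denoted $\bar x$.

A \textit{link} is a path whose edges lie alternately outside and inside $M$,
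with the first and last outside. It is a \textit{$j$-link} if it has $j$ edges
outside $M$; it then has length $2j-1$ and \textit{weight} $2^{-j}$. The
$j$-links from a vertex have total weight one. The reverse of a link is a link.
A link ending at $y$ \textit{leads to} $\bar y$, and can be continued by the edge
$y\bar y$ and any link from $\bar y$. Each vertex of a link has exactly one
\textit{side edge}, which belongs to neither the link nor $M$.

\begin{lemma}\label{lem_mixing}
Let $K_j(x,y)$ be the total weight of the $j$-links from $x$ to $y$. If the girth
exceeds $6t$, then for nonnegative vectors $\alpha,\beta$,
\[
\frac1t\sum_{j=2t}^{3t-1}\alpha^{T}K_j\beta\leq
\frac{\|\alpha\|_1\|\beta\|_1}{n}+\frac{4}{\eps t}\|\alpha\|_2\|\beta\|_2 .
\]
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix, regard $M$ as a permutation matrix, and put
$Q=\frac12(A-M)M$. Then $Q$ is doubly stochastic, $K_j=Q^jM$ and $AM=2Q+I$. If
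$f$ is orthogonal to the constants, then $f^TAMf\leq(3-\eps)\|f\|_2^2$. Thus
$f^T(I-Q)f\geq\frac{\eps}{2}\|f\|_2^2$, and $(I-Q)^{-1}$ has norm at most
$2/\eps$ on this subspace. There,
$\sum_{j=2t}^{3t-1}Q^j=(I-Q)^{-1}(Q^{2t}-Q^{3t})$ has norm at most $4/\eps$.
The constant components of $\alpha$ and $\beta$ give the first term.
\end{proof}

If $e$ is an edge at $x$, a vertex is \textit{within $r$ beyond $e$} if it is the
end of a path of length between $1$ and $r$ which leaves $x$ along $e$. The
following terms refer to a vertex set $Z$.
\begin{itemize}
\item $Z$ is \textit{$r$-convex} if it contains every path of length at most $r$
whose ends are in $Z$.
\item A \textit{tip} is a vertex $x\in Z$ whose only neighbour in $Z$ is
$\bar x$.
\item A vertex is \textit{$r$-clear} if no vertex of $Z$ is within $r$ beyond
either of its edges outside $M$. A tip of an $r$-convex set is $r$-clear.
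\item A link is \textit{$r$-free} if it has no internal vertex in $Z$, and no
vertex of $Z$ is within $r$ beyond any of its side edges.
\item $(Z,Y)$ is \textit{$(h,\ell)$-good} if $Z$ is $8h$-convex, $Y$ is a set of
tips, and for $1\leq r\leq h$ every $r$-clear vertex has an $r$-free link of
length at most $\ell$ to $Y$.
\end{itemize}
Goodness is preserved by decreasing $h$ or increasing $\ell$.

\begin{lemma}\label{lem_convex}
Let $Z$ be $8h$-convex and let $Y$ be a set of tips.
\begin{enumerate}
\item[(i)] For $j\geq2$, the $j$-links from a given vertex which end in $Z$ and
have no internal vertex in $Z$ have total weight at most $2^{-\min(j,2h)}$.
\item[(ii)] Let $x$ be $3r$-clear, where $1\leq r\leq h$, and let $P$ be a
uniformly random $j$-link from $x$, ending at $y$. With probability
$1-O(j2^{-r/2})$ the following hold: $P$ is $r$-free; $y,\bar y\notin Z$; and if
$j\geq4h$, then $\bar y$ has distance more than $3h$ from $Z$.
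\item[(iii)] If every $3h$-clear vertex has an $h$-free link of length at most
$\ell$ to $Y$, then $(Z,Y)$ is $(h,\ell+2)$-good.
\item[(iv)] Suppose $(Z,Y)$ is $(h,\ell)$-good. Form $Z^+$ by adding paths of
length at most three, each starting in $Z\setminus Y$ and otherwise outside $Z$.
Then $(Z^+,Y)$ is $(h-3,\ell+2)$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a nontrivial path an \textit{approach} if it ends in $Z$ and has no internal
vertex in $Z$. Convexity gives the following fact.
\begin{quote}
(F) A vertex outside $Z$ starts at most one approach of length at most $4h$.
A vertex in $Z$ starts none of length between $2$ and $8h$.
\end{quote}

(i) Put $m=\min(j,2h)$. By (F), each sequence of the first $j-m$ choices has at
most one suitable completion.

(ii) Generate $P$, followed by $y\bar y$, as a random walk. At each vertex until
it hits $Z$, there is at most one approach of length at most $4h$ in the forward
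direction. The walk follows it for the next $r$ edges with probability at most
$2^{-\lfloor r/2\rfloor}$. Suppose this never happens. An approach from $x$ whose
first edge is outside $M$ has some length $d>3r$, and the walk uses fewer than
$r$ of its last $\min(d,4h)$ edges. So more than $2r$ of its edges are unused,
and more than $3h$ are unused if $d\geq4h$. This gives all three assertions.

(iii) Let $x$ be $r$-clear. By (F), one of its edges $xy\notin M$ has no vertex
of $Z$ within $4h$ beyond it. Then $\bar y$ is $3h$-clear, and $x,y,\bar y$
followed by the given link from $\bar y$ is $r$-free.

(iv) Extending both ends of a short path to $Z$ shows that $Z^+$ is
$(8h-6)$-convex. The vertices of $Y$ remain tips. Let $x$ be $3(h-3)$-clear for
$Z^+$, and take a link $P$ from $x$ to $Y$ which is $h$-free for $Z$. Suppose a
new vertex is internal to $P$, or is within $h-3$ beyond a side edge. Its
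attaching path must pass through an end of $P$, since $P$ is $h$-free. This is
impossible at $x$, which is clear, and at the end in $Y$, where nothing was
attached. Thus $P$ is $(h-3)$-free for $Z^+$, and (iii) applies.
\end{proof}

\section{Main result}

In the next two lemmas, put $\rho=2^{-s^3}$ and $t=s^5$, and call a vertex
\textit{remote} if its distance from $Z$ exceeds $3s^4$. The first lemma scatters
edges of $M$ evenly through the graph.

\begin{lemma}\label{lem_seeds}
Let $Z$ be $8s^4$-convex, possibly empty. Suppose that for some vertices $w$ a
link $P_w$ from $w$, of length at most $s^{400}$, is given. Then there is a
vertex set $B$ such that, with $W=\{\bar b:b\in B\}$ and $Z'=Z\cup B\cup W$, the
following hold for every vertex $x$.
\begin{enumerate}
\item[(i)] The vertices of $B$ have distance more than $9s^2$ from each other and
from $Z$. In particular, $Z'$ is $8s^2$-convex.
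\item[(ii)] For $t\leq j\leq5t$, the $j$-links from $x$ to $B$ have total weight
at most $1.01\rho$. The same holds for $W$.
\item[(iii)] If $x$ is $3s^2$-clear for $Z'$ and $4t\leq j\leq5t$, then the
$j$-links from $x$ to $B$ which are $s^2$-free for $Z'$ have total weight at
least $0.9\rho$. The same holds for $W$.
\item[(iv)] At most a quarter of the $t$-links from $x$ lead to a vertex $w$ for
which $P_w$ is given and has distance at most $s^2$ from $B\cup W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $\rho$. Let $B$ consist of the
marked vertices with no other marked vertex, and no vertex of $Z$, within
distance $9s^2$. Then (i) holds. The $2^j$ links in (ii) have distinct ends, so
each instance of (ii) fails with probability at most $\exp(-2^{t/2})$.

Suppose that $f(w)\in[0,1]$ depends only on marks within distance $10s^2$ of the
links from $w$ of length at most $s^{400}$. Let $f_x$ be the average of $f(w)$
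over the $2^t$ vertices to which the $t$-links from $x$ lead. Group these links
by their first $t-6s^2$ choices. Different groups depend on disjoint sets of
marks, so Hoeffding's inequality gives
\begin{equation}\label{eq_conc}
\Pr\bigl(|f_x-\mathbb E f_x|>\rho/100\bigr)\leq\exp(-2^{t/2}).
\end{equation}

For (iv), let $f(w)$ indicate that $P_w$ is given and has a marked vertex within
distance $s^2+1$. Its mean is $o(1)$.

For (iii), put $f(w)=0$ unless $w$ is remote. For remote $w$, let $f(w)$ be the
total weight of the $(j-t)$-links from $w$ which are $s^4$-free for $Z$, lead to
a remote vertex, end at a marked vertex, and have no other marked vertex within
distance $10s^2$. These links end in $B$ and are $s^2$-free for $Z'$. By Lemma
\ref{lem_convex}(ii) and the choice of $\rho$, we have
$\mathbb Ef(w)=(1-o(1))\rho$. For $W$, require instead that the partner of the
end be the marked vertex.

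Each failure of (ii) or event in \eqref{eq_conc} depends on marks within distance
$s^{401}$ of $x$, and shares a mark with at most $2^{s^{402}}$ others. By Lemma
\ref{lem_lll}(i) we can avoid them all. This proves (ii) and (iv).

Now let $x$ be as in (iii). Apply Lemma \ref{lem_convex}(ii) to both $Z$ and
$Z'$, with $r=s^2$. All but an $o(1)$ proportion of the $t$-links from $x$ are
$s^2$-free for $Z'$, end outside $Z'$, and lead to a remote vertex. In particular
$f_x\geq0.98\rho$. By (ii), the exceptional $t$-links contribute only $o(\rho)$
to $f_x$. Continuing the others by the links counted in $f$ proves (iii).
\end{proof}

The next lemma joins tips by a robustly matchable system of links, while keeping
$Y$ reachable.

\begin{lemma}\label{lem_main}
Let $(Z,Y)$ be $(s^4,\ell)$-good, where $\ell\leq s^{400}$. Let $X$ be a set of
tips disjoint from $Y$, each coloured black or white. Then there are sets $B,W$
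as in Lemma \ref{lem_seeds}(i), coloured black and white respectively, and a
family $\mathcal L$ of links with the following properties.
\begin{enumerate}
\item[(i)] Each link joins a black and a white vertex of $X\cup B\cup W$, has
length less than $10t$, and has no internal vertex in $Z'=Z\cup B\cup W$. Links
without a common end are disjoint.
\item[(ii)] If $X^\circ\subseteq X$ has equally many black and white vertices,
then some pairwise disjoint links of $\mathcal L$ have exactly
$X^\circ\cup B\cup W$ as their set of ends.
\item[(iii)] If $Z^*$ is the union of $Z'$ and the links in any subfamily
$\mathcal K\subseteq\mathcal L$, then $(Z^*,Y)$ is $(s,\ell+3t)$-good. Every edge
of $G[Z^*]$ lies in $G[Z']$ or in a link of $\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each remote $w$, fix a link $P_w$ from $w$ to $Y$ which is $s^4$-free for $Z$
and has length at most $\ell$. Apply Lemma \ref{lem_seeds}. Call the vertices of
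$B\cup W$ \textit{seeds} and those of $X\cup B\cup W$ \textit{terminals}. All
terminals are tips of $Z'$.

Each terminal makes $D=t^2$ independent choices. For each choice, it takes $j$
uniformly from $\{4t,\dots,5t-1\}$, and then takes a uniformly random $j$-link
among those which are $s^2$-free for $Z'$ and go to a seed of the opposite
colour. By Lemma \ref{lem_seeds}(iii), a particular $j$-link is obtained with
probability at most
\begin{equation}\label{eq_choice}
2^{-j}/(0.9\rho t).
\end{equation}
Let $\mathcal L$ be the family of chosen links. Freeness has the following
consequence.
\begin{quote}
$(*)$ If a path of length at most $s^2$ goes from an internal vertex of a chosen
link to $x\in Z'$, and has no other vertex in $Z'$, then $x$ is an end of that
link.
\end{quote}

Call a vertex \textit{far} if its distance from $Z'$ exceeds $s^2/2$. We claim
that
\begin{equation}\label{eq_load}
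\text{the expected number of choices containing a given far vertex is at most }
2^{-s^2/5}.
\end{equation}
A chosen link through a far vertex $z$ consists of $z\bar z$, an $i$-link from
$z$ and an $i'$-link from $\bar z$. Here $s^2/4\leq i,i'\leq5t$, and the larger
index is at least $2t$. For fixed indices, the possibilities for the longer part
have total weight at most $2.02\rho+2^{-2s^4}\leq3\rho$, by Lemma
\ref{lem_seeds}(ii) and Lemma \ref{lem_convex}(i) for $Z$. Those for the shorter
part have total weight at most $2^{-s^2/4}$, by Lemma \ref{lem_convex}(i) for
$Z'$. At most $2D$ choices can produce a given link. Using \eqref{eq_choice} and
summing over $i,i'$ gives \eqref{eq_load}.

We exclude three families of events by Lemma \ref{lem_lll}(ii), with the choices
as variables. Each family will contribute $o(1)$ to the sum for any one variable.

\medskip\noindent\textit{Conflicts.}
Two links \textit{conflict} if they have no common end and are joined by a path
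of length at most $8s$, possibly zero, which avoids $Z'$. The ends of such a path
are far. Otherwise, a nearest vertex of $Z'$ would be an end of both links by
$(*)$. For each pair of variables, exclude the event that their links conflict.
Fixing one link and using \eqref{eq_load}, we see that the contribution is
$O(t2^{8s}2^{-s^2/5})=o(1)$.

\medskip\noindent\textit{Failures of Hall's condition.}
Let $U$ be a set of terminals of one colour and $U'$ a set of seeds of the other.
Suppose that $|U'|<|U|\leq0.52\rho n$, and that $U\cup U'$ is connected when
vertices at distance at most $10t$ are declared adjacent. Exclude the event that
all choices made by $U$ end in $U'$.

Let $\alpha(w)$ be the total weight of the $t$-links from $U$ which lead to $w$
and have no internal vertex in $Z$. Define $\beta$ in the same way from $U'$.
Both vectors have sum at most $|U|$. Reversing the links and using Lemmas
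\ref{lem_seeds}(ii) and \ref{lem_convex}(i), we see that their entries are at
most $1.02\rho$. Split each $j$-link from $U$ to $U'$ into a $t$-link, a
$(j-2t)$-link and a $t$-link. By \eqref{eq_choice} and Lemma \ref{lem_mixing},
the probability that a choice ends in $U'$, averaged over $U$, is at most
\[
\frac{1}{0.9\rho|U|}
\left(\frac{|U|^2}{n}+\frac{4}{\eps t}\,1.02\rho|U|\right)\leq0.6 .
\]
By the inequality of arithmetic and geometric means, the event has probability
at most $0.6^{D|U|}$. It involves $D|U|$ variables, and $0.6e^{1/4}<0.78$. By
connectedness, a terminal belongs to $2^{O(tm)}$ pairs $(U,U')$ with $|U|=m$.
The contribution is therefore at most $\sum_{m\geq1}2^{O(tm)}0.78^{t^2m}=o(1)$.

\medskip\noindent\textit{Loss of access to $Y$.}
Call a remote vertex $w$ \textit{usable} if no seed is within distance $s^2$ of
$P_w$. Let $A_w$ consist of the vertices of $P_w$ and those within $s$ beyond its
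side edges. For usable $w$, the only vertex of $A_w$ in $Z'$ is the end $y\in Y$
of $P_w$. If a vertex of $A_w$ is not far, then $y$ is its nearest vertex of
$Z'$. As $y$ is not a terminal, $(*)$ shows that chosen links can meet $A_w$ only
in far vertices.

For each vertex $x$, consider the usable vertices $w$ to which the $t$-links from
$x$ lead. Their sets $A_w$ are disjoint. Put $q=\lceil2^t/(40t)\rceil$. By
\eqref{eq_load}, the expected number $\mu$ of choices meeting their union
satisfies
\[
\mu\leq2^t(\ell+1)2^s2^{-s^2/5}=o(q).
\]
For each set of $q$ variables capable of meeting this union, exclude the event
that they all do so. For fixed $x$, these events contribute at most
$e^{q/4}\mu^q/q!\leq e^{-q}$. A variable is relevant to at most $2^{s^{402}}$
vertices $x$, so the contribution is again $o(1)$.

\medskip
Fix an outcome avoiding all three families. The absence of conflicts gives (i).

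For (ii), consider the bipartite graph on $X^\circ\cup B\cup W$ whose edges are
the links. Summing Lemma \ref{lem_seeds}(ii) over $x$ gives
$|B|\leq1.01\rho n$. Distinct tips of $Z$ have disjoint sets of vertices within
$s^4$ beyond their edges outside $M$, so $|X|\leq2^{-s^4}n$. Thus the two sides
have a common size $m\leq1.02\rho n$. If there is no perfect matching, Hall's
condition fails for a set of size at most $\lceil m/2\rceil\leq0.52\rho n$ on one
of the sides. Take a minimal subset $U$ of it whose own choices have a set $U'$
of fewer than $|U|$ ends. By minimality $U\cup U'$ is connected by links, so an
excluded event has occurred. This proves (ii).

For (iii), consider a path of length at most $8s$ with ends in $Z^*$, no internal
vertex in $Z^*$, and no edge in $G[Z']$ or in a link of $\mathcal K$. Its ends
cannot both be in $Z'$, by convexity. Freeness excludes exactly one end in $Z'$.
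So both ends are internal to links. If these links share an end, there is a short
cycle, and otherwise they conflict. Hence no such path exists. This proves that
$Z^*$ is $8s$-convex and has the stated edges. In particular, the vertices of $Y$
are still tips.

Finally, let $x$ be $3s$-clear for $Z^*$. Apply Lemma \ref{lem_convex}(ii) to
$Z^*$ and $Z$, with $r=s$. All but an $o(1)$ proportion of the $t$-links from $x$
are $s$-free for $Z^*$, end outside $Z^*$, and lead to a remote vertex $w$. At
most $2^t/4$ of these vertices are not usable. Fewer than $q$ chosen links meet
the sets $A_w$ of the usable ones, and each has at most $10t$ vertices, so they
meet at most $2^t/4$ of these sets. Some suitable $t$-link can therefore be
continued by $P_w$ to an $s$-free link to $Y$. Lemma \ref{lem_convex}(iii)
completes the proof.
\end{proof}

\begin{theorem}\label{thm_main}
For every $\eps>0$ there is a $g$ such that every cubic graph $G$ with
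$\lambda(G)\leq3-\eps$ and girth at least $g$ is 3-edge-colourable.
\end{theorem}

\begin{proof}
Choose $k$ large in terms of $\eps$. Steps 1--3 construct a set $S$ which can
complete a colouring whenever the rest of the 2-factor consists of paths ending
at its ports. Steps 4 and 5 produce such paths. Every length parameter $\ell$
which arises is at most $k^{301}$, and we omit it from the notation.

\medskip\noindent\textit{Step 1: the ports.}
Apply Lemma \ref{lem_seeds} with $Z=\emptyset$ and $s=k^{60}$, and put $Y=B$. By
Lemmas \ref{lem_seeds}(iii) and \ref{lem_convex}(iii), the pair $(B\cup W,Y)$ is
$k^{120}$-good. For each $z\in Y$, choose a path $abcd$ in $G-M$ with $b=\bar z$.
This path and its four incident edges of $M$ form a \textit{port}, with
\textit{entrance} $z$, \textit{entrance edge} $zb$ and \textit{roots}
$\bar a,\bar c,\bar d$. Colour $a,\bar c,\bar d$ black and $\bar a,d$ white. Each
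port will eventually be put in one of three states.
\begin{center}
\begin{tabular}{l|l|l|l|l}
state & matching edges & $b$ & $c$ & uncovered roots\\ \hline
closed & $zb,\ a\bar a,\ c\bar c,\ d\bar d$ & white & black & none\\
open, $z$ black & $ab,\ c\bar c,\ d\bar d$ & white & black & $\bar a$\\
open, $z$ white & $ab,\ cd$ & black & white & $\bar a,\bar c,\bar d$
\end{tabular}
\end{center}
In each state, all other edges of the port have ends of different colours. The
number of black uncovered roots minus the number of white ones is $0$, $-1$ and
$1$, respectively. Let $Z_0$ be the union of the ports. The roots are tips, and
$(Z_0,Y)$ is $k^{100}$-good by Lemma \ref{lem_convex}(iv).

\medskip\noindent\textit{Step 2: the network.}
Apply Lemma \ref{lem_main} to $Z_0$, with $s=k^{25}$ and with the roots as $X$.
Add the seeds and \textit{all} the links, obtaining a $k^{25}$-good pair
$(Z_1,Y)$. Call these links the \textit{network}. Each has odd length and ends of
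opposite colours, so colour its vertices alternately. This is consistent:
intersecting links share an end, and by the girth they intersect in a common
initial segment.

\medskip\noindent\textit{Step 3: closing the outgoing edges.}
The set $Z_1$ is closed under taking partners. Thus $\partial Z_1$ is a cut of
the 2-factor $G-M$, and has even size. Each entrance accounts for two of its
edges. For each of the remaining edges $py$, with $p\in Z_1\setminus Y$, let $q$
be the other neighbour of $y$ in $G-M$. Attach one of the paths $p,y,\bar y$ and
$p,y,q,\bar q$, coloured alternately from $p$. The two options end in different
colours, so we can arrange that exactly half of the new ends are black. By
convexity, these paths are disjoint and nonadjacent outside $Z_1$, and their new
ends are tips.

By Lemma \ref{lem_convex}(iv), we may apply Lemma \ref{lem_main} with $s=k^5$ and
with these ends as $X$. This time add the seeds and only the disjoint links given
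by part (ii) for $X^\circ=X$. Colour the links alternately. We obtain a
$k^5$-good pair $(Z_2,Y)$. Put $S=Z_2\setminus Y$.

Every vertex of $Z_2\setminus Z_1$ has exactly two neighbours in $S$, both of the
opposite colour, and one edge in $\partial S$. The only edges of $\partial S$
incident with $Z_1\setminus Y$ are the entrance edges.

Suppose states are assigned to the ports so that equally many black and white
roots are uncovered. By Lemma \ref{lem_main}(ii), disjoint network links pair up
these roots and the seeds of Step 2. Take the following edges:
\begin{itemize}
\item the matching edges specified by the states;
\item the edges outside $M$ on the selected network links;
\item the edges of $M$ at all other internal vertices of network links;
\item all edges of $\partial S$ other than entrance edges.
\end{itemize}
They cover each vertex of $S$ exactly once, and every remaining edge of $G[S]$
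has ends of different colours. We call this \textit{completing $S$}. Completing
$S$ with all ports closed gives a bipartite 2-factor of $G[S]$. In particular,
$|S|$ is even.

Call a matching $M^*$ \textit{admissible} if it covers $V(G)\setminus S$, has no
edge in $G[S]$, and contains all of $\partial S$ except possibly some entrance
edges. We claim that
\begin{quote}
$(**)$ if $M^*$ is admissible and $G-S-M^*$ has no cycle, then $G$ is
3-edge-colourable.
\end{quote}
Indeed, open exactly the ports whose entrance edges are not in $M^*$. Then
$G-S-M^*$ consists of paths whose ends are precisely the open entrances. Since
$n-|S|$ is even, an even number of these paths have odd order. Colour all the
paths alternately, giving black ends to half of those of odd order. Equally many
open entrances are now black and white, and therefore equally many black and
white roots are uncovered. Completing $S$ extends $M^*$ to a perfect matching
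whose complement is properly coloured black and white. This proves $(**)$.

\medskip\noindent\textit{Step 4: an admissible matching.}
Let $S^+$ consist of $S$ and its neighbours. By convexity, the outer ends of the
edges of $\partial S$ are distinct and nonadjacent. As $G$ is cubic,
$|S^+|=|S|+|\partial S|$ is even. Hence the set $X$ of vertices outside $S^+$
with partners in $S^+$ has even size. These vertices are tips of $S^+\cup X$, and
$(S^+\cup X,Y)$ is $k^4$-good by Lemma \ref{lem_convex}(iv).

For this step only, colour half of $X$ black and half white. Apply Lemma
\ref{lem_main} with $s=k$, and add the seeds and the disjoint links given by part
(ii) for $X^\circ=X$. We obtain a $k$-good pair $(Z_3,Y)$, with $Z_3$ closed under
taking partners. Let $M_1$ consist of $\partial S$, the edges outside $M$ on
these new links, and the edges of $M$ disjoint from $Z_3$. Then $M_1$ is
admissible, and $F_1=G-S-M_1$ is 2-regular.

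Call a directed edge $pq$ of $F_1$ \textit{eligible} if $q$ has distance more
than $3k+1$ from $Z_3$. Every directed path of length $10k$ in $F_1$ contains an
eligible edge. To see this, note that the edges of $F_1$ inside $Z_3$ all belong
to $M$, so no two are consecutive. By (F), the distance from $Z_3$ along a path
without an eligible edge first strictly decreases, is then constant for at most
one edge, and then strictly increases, where any of these stages may be empty.
Such a path has length at most $6k+4$.

\medskip\noindent\textit{Step 5: destroying the cycles.}
For each eligible edge $pq$ we define a \textit{diversion}. Choose a $k$-free
link from $\bar q$ to an entrance $z$, and let $P$ be this link preceded by
$q\bar q$. Regard the edge at $q$ other than $pq$ and $q\bar q$ as its side edge.
For each vertex $x$ of $P$, with side edge $xy$, the vertices $y,\bar y$ are
outside $Z_3$ and $\bar y$ is $1$-clear. Choose a $1$-free link $P_x$ from
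$\bar y$ to an entrance. These links lie in different branches of a tree, so they
are disjoint from each other and from $P$.

The diversion deletes from $M_1$ every edge incident with $P$ or with some $P_x$.
All the deleted edges belong to $M$. It then adds the side edges of $P$ and the
edges outside $M$ on the links $P_x$. The resulting matching is admissible. In
its complement in $G-S$, a walk along $pq$ continues along $P$ and ends at $z$.
Put $R=k^{302}$. All the changes lie within distance $R$ of $q$, on the side away
from $p$.

Mark each eligible directed edge independently with probability $1/2$. Perform
the diversion at each marked edge which has no other marked edge within distance
$3R$. These diversions are disjoint, so they produce an admissible matching
$M^*$. Put $F^*=G-S-M^*$. The edges of $F^*$ at a vertex are determined by the
marks within distance $5R$.

Follow $F^*$ from a given directed edge, revealing the marks within distance
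$5R$ as the walk proceeds. We consider only a bounded number of steps, so the
region involved is a tree. We claim that, whatever has been revealed, the walk
ends in the next $20R$ steps with probability at least a constant
$\eta=\eta(k)>0$.

Suppose first that no unrevealed edge within distance $30R$ of the current vertex
is marked. This determines the next $20R$ steps. If the walk has not ended after
$10R$ steps, it is out of reach of all diversions and follows $F_1$. Within
$10k$ more steps it traverses an eligible edge. Now mark this one edge as well.
Its diversion is performed, cancels no other diversion, and does not alter the
earlier part of the walk. The walk then ends within $R$ further steps. In either
case, one particular assignment to a number of unrevealed marks bounded in terms
of $k$ makes the walk end. This proves the claim.

For a path $P$ of length $L$ in $G-S$, let $A_P$ be the event $P\subseteq F^*$.
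At most $L+1$ paths of length $L$ in $F^*$ pass through a given vertex $x$, and
each extends at least $L/2$ steps from $x$ in some direction. Therefore
\[
\sum_{P\ni x}\Pr(A_P)\leq3(L+1)(1-\eta)^{\lfloor L/(40R)\rfloor-1}.
\]
If $A_P$ and $A_{P'}$ share a variable, then $P'$ contains one of the at most
$(L+1)2^{12R}$ vertices within distance $11R$ of $P$. Choose $L$ large in terms
of $k$, and then the girth large in terms of $L$. Lemma \ref{lem_lll}(i) gives an
outcome in which $F^*$ has no path of length $L$. It then has no cycle, and
$(**)$ completes the proof.
\end{proof}

\begin{theorem}\label{thm_resistance}
For every $\eps>0$ there are $g$ and $C$ with the following property. If a cubic
graph $G$ with $\lambda(G)\leq3-\eps$ has $c$ cycles of length less than $g$,
then $r(G)\leq Cc$. If $G$ is a snark, then also $\omega'(G)<2Cc$.
\end{theorem}

\begin{proof}
Assume $\eps\leq1$, and take $g$ from Theorem \ref{thm_main} for
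$\eps^2/5400$. There is a Hamiltonian cubic graph $J$ of girth at least $g$
\cite{Sachs}, say on $2m$ vertices. Deleting an edge of a Hamilton cycle leaves a
Hamilton path with $m$ chords.

Let $E_0$ be a set of at most $c$ edges of $G$ meeting all cycles of length less
than $g$. If $n<(m+1)2^{g+3}c$, the bound on $r(G)$ is trivial for a suitable
$C$. Otherwise, greedily choose a set $E_1$ of $m|E_0|$ edges at distance at
least $g$ from each other and from $E_0$. Subdivide each edge of $E_0$ with $2m$
vertices, regarded as a copy of the Hamilton path of $J$. Assign a different edge
$ab\in E_1$ to each chord $pq$ of each copy. Replace $ab$ by a path
$a,p^*,q^*,b$, and add $pp^*$ and $qq^*$. Call the resulting cubic graph $G'$.

We check that $G'$ has girth at least $g$. A shorter cycle cannot consist only of
old vertices or only of new ones. Each of its maximal subpaths of old vertices
either joins the two ends of one edge of $E_1$, or has both ends on edges of
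$E_0$. The first case gives a short cycle in $G-E_0$. So the cycle passes between
the ends of a copy of the Hamilton path using only new vertices. This takes at
least $g-1$ edges, a contradiction.

Let $H$ and $H'$ be the bipartite double covers of $G$ and $G'$. Their second
eigenvalues are $\lambda(G)$ and $\lambda(G')$. Every subdivided edge became a
path of odd length, so $H'$ contains a subdivision of $H$. Every vertex of $H'$
is within distance two of $V(H)$. Given a cut of $H'$, let $X'$ be a side for
which $X=X'\cap V(H)$ contains at most half of $V(H)$. By \eqref{eq_cheeger},
$|\partial X'|\geq\eps|X|/2$, and so
\[
|X'|\leq10|X|+10|\partial X'|\leq30|\partial X'|/\eps .
\]
Applying \eqref{eq_cheeger} again gives $\lambda(G')\leq3-\eps^2/5400$. Thus $G'$
is 3-edge-colourable, and so is its subgraph $G-E_0-E_1$. Hence
$r(G)\leq(m+1)c$. The last assertion follows from Allie's inequality
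$\omega'(G)<2r(G)$ \cite{Allie}.
\end{proof}

\begin{corollary}
Every cubic Ramanujan graph of sufficiently large girth is 3-edge-colourable. For
each $\eps>0$, so is every cubic Cayley graph with $\lambda_2\leq3-\eps$ and
sufficiently large girth.
\end{corollary}

\begin{proof}
Bipartite cubic graphs are colourable by K\"onig's theorem. A nonbipartite cubic
Ramanujan graph has $\lambda(G)\leq2\sqrt2$. A nonbipartite cubic Cayley graph
with $\lambda_2\leq3-\eps$ has $\lambda_n\geq-3+\eps'$, where $\eps'>0$ depends
only on $\eps$ \cite{Biswas}. Theorem \ref{thm_main} applies in both cases.
\end{proof}

For general graphs our proof needs the bound on the least eigenvalue, in Lemma
\ref{lem_mixing}. Removing it would be the next step towards Conjecture
\ref{con_cyclic}.

\begin{problem}
Does Theorem \ref{thm_main} hold with $\lambda_2$ in place of $\lambda(G)$?
\end{problem}

\end{document}
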